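# Severi degrees with any number of nodes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Göttsche–Yau–Zaslow formula, and its extension to certain singular toric surfaces by Liu and Osserman, count $\delta$-nodal curves in $|dH|$ when $\delta$ is at most linear in $d$. The number of nodes can be quadratic in $d$. We prove that on every normal complex projective surface, the leading factor of the formula gives the Severi degree up to a factor $d^{O(d)}$, uniformly for $0\le\delta\le\dim|dH|-O(d)$. In particular, at a fixed density of nodes, Severi degrees grow exponentially in $\dim|dH|$ at an explicit rate which does not depend on the surface.

## 1. Introduction

Two kinds of results are available for counting nodal curves on surfaces. The first kind allows any number of nodes but requires a special surface. Examples are the recursions of Caporaso–Harris [CH] and Vakil [Va], Mikhalkin's count on toric surfaces [Mi], and the formulas of Bryan–Leung [BL] for primitive classes on K3 surfaces. The second kind allows any surface but only few nodes. In this paper we allow both to be arbitrary, and determine the count asymptotically.

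**Notation 1.1.** Let $Y$ be a normal complex projective surface, $L$ a line bundle, and $r=\dim|L|$. A curve is *$\delta$-nodal* if it is reduced, lies in the smooth locus of $Y$, and has $\delta$ nodes as its only singularities. Such curves form the Severi scheme in $|L|$. Its components have dimension at least $r-\delta$, and its tangent space at a curve $\{f=0\}$ with nodes $Z$ is $H^0(I_Z\otimes L)/\mathbb Cf$. A component is *regular* if it is generically reduced of dimension $r-\delta$.

The Severi degree $N^\delta(Y,L)$ is the total degree of the regular components. It counts the $\delta$-nodal curves through $r-\delta$ general points which are reduced isolated solutions of this problem. We write $N^\delta_{\rm irr}(Y,L)$ for the contribution of irreducible curves. We write $N^\delta_{\rm tot}(Y,L)$ for the total degree of all generically reduced components, of any dimension.

Let $D=q\,d/dq$, and let $G_2$ be the second Eisenstein series, so that
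$$E(q):=DG_2(q)=\sum_{w,\ell\ge1}w^2\ell\,q^{w\ell}=q+6q^2+12q^3+\cdots .$$
The following was conjectured by Göttsche [Gö] and proved by Tzeng [Tz], with the ampleness bound due to Kool–Shende–Thomas [KST]. See [BD] for a recent account.

**Theorem 1.2.** *There are universal power series $B_1,B_2$ such that, if $Y$ is smooth and $L$ is $\delta$-very ample without higher cohomology, then*
$$N^\delta(Y,L)=[q^\delta]\left(\frac{E(q)}q\right)^{r-\delta}\frac{D^2G_2}{q}\,\frac{B_1^{K^2}B_2^{L\cdot K}}{(\Delta\, D^2G_2/q^2)^{\chi(\mathcal O_Y)/2}},$$
*where $\Delta$ is the modular discriminant.*

Liu and Osserman [LO], building on Ardila and Block [AB], proved a version for a family of toric surfaces with rational double points. The singularities contribute correction factors, and the first factor is unchanged. For $L=H^d$ all of these results need $\delta=O(d)$, as do the improved thresholds of Kleiman–Shende [KS].

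Beyond this range, nonreduced curves interfere with the known methods, and on surfaces of general type the Severi scheme can have components of excess dimension [CC]. Asymptotic results are known in fixed genus on rational surfaces [DI, IKS]. On a general surface, however, we know of no earlier determination of the exponential growth rate of $N^\delta$. Our main theorem shows that it is governed by the first factor in Theorem 1.2.

**Notation 1.3.** Set $c(n,\delta)=[q^\delta](E(q)/q)^n$.

**Theorem 1.4.** *Let $Y$ be a normal complex projective surface, $H$ a very ample line bundle, and $L_0$ any line bundle. Put $L=L_0\otimes H^d$ and $r=\dim|L|$. There is a constant $C$ such that for all $d\ge C$ and all $0\le\delta\le r-Cd$,*
$$d^{-Cd}\,c(r-\delta,\delta)\le N^\delta_{\rm irr}(Y,L)\le N^\delta(Y,L)\le N^\delta_{\rm tot}(Y,L)\le d^{Cd}\,c(r-\delta,\delta).$$
*For all larger $\delta$ we have $N^\delta_{\rm tot}(Y,L)\le d^{O(d)}$.*

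When $\delta/r$ stays away from $0$ and $1$, the logarithm of $c(r-\delta,\delta)$ has order $d^2$, while the error is $O(d\log d)$. We obtain the following universal law.

**Corollary 1.5.** *Let $L$ be ample on a normal complex projective surface $Y$, and let $r_d=\dim|L^d|$. If $\delta_d/r_d\to\rho\in[0,1)$, then*
$$\lim_{d\to\infty}\frac{\log N^{\delta_d}(Y,L^d)}{r_d}=\kappa(\rho):=\inf_{0<q<1}\big((1-\rho)\log E(q)-\log q\big).$$

We do not determine the factor $d^{O(d)}$, which contains the dependence on $K$ and on the singularities. We also make no claim about generically nonreduced components.

We now outline the proof, which does not use Theorem 1.2. After background in §2, we bound the number of floor diagrams of a triangle from below by a random construction in §3. In §4 we transplant the resulting curves to $Y$. This combines initial monomials along a flag, as in Okounkov [Ok], with the patchworking method of Viro and Shustin [Sh].

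The upper bound is the main difficulty, since $Y$ need not have a useful degeneration. We project $Y$ to the plane. The curves to be counted then become points of a linear section of a plane Severi variety, and this section has dimension only $O(d)$. Its degree is exponentially too large, so Bézout's theorem does not suffice. However, if the point conditions approach a single point of $Y$, our curves are confined to a small non-archimedean region of this section. In §5 we estimate the degree of that region tropically. In §6 we prove a local substitute for Bézout's theorem, and in §7 we apply it. The main results and some examples follow in §8.

Throughout, $e=H^2$. Implied constants depend only on $(Y,H,L_0)$.

## 2. Severi degrees via diagrams and tropical curves

We first recall the enumerative results that we use, starting with a standard fact.

**Lemma 2.1.** *Let $\mathcal V$ be a smooth locally closed subvariety of pure dimension $n$ in a linear system on a surface, with reduced members. The hyperplanes defined by $n$ general points meet $\overline{\mathcal V}$ transversely in $\deg\mathcal V$ points, all in $\mathcal V$.*

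*Proof.* The hyperplanes defined by points have no common zero. So each general one lowers the dimensions of $\overline{\mathcal V}$ and of its boundary. The space of members of $\mathcal V$ with $n$ marked smooth points is smooth of dimension $2n$, and tuples containing a singular point have smaller dimension. Now apply generic smoothness to the evaluation map. ∎

**Definition 2.2.** Fix $m\ge2$ and put $p=e\binom m2$. The integers $1,\dots,m-1$ are called *gaps*. An *edge* is a pair $(w,I)$ consisting of a weight $w\ge1$ and a nonempty interval $I$ of gaps. Its length is $\ell=|I|$, and it *covers* the gaps in $I$.

A *diagram* assigns to each gap $k$ an ordered list of edges covering $k$, subject to two conditions:

- (a) For each $k$, the edges in all the lists which cover $k$ have total weight $ek$.
- (b) Each list contains an edge of length one.

Its multiplicity is $\prod w^2$. Let $S(n)$ be the sum of the multiplicities of the diagrams with $n$ edges.

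By (a), every diagram has $\sum w\ell=p$. Let $T_m$ be the triangle $i,j\ge0$, $i+ej\le em$. Regard $(w,[a,b])$ as an edge from vertex $a$ to vertex $b+1$, and attach $em$ unbounded edges to vertex $m$. A diagram then becomes a connected marked floor diagram for $T_m$ of cogenus $p-n$. The theorem of Brugallé–Mikhalkin ([BM, Theorem 3.6]; see [AB, §2]) therefore gives the following.

**Theorem 2.3.** *At least $S(p-\delta)$ irreducible $\delta$-nodal curves in $(\mathbb C^*)^2$ with Newton polygon $T_m$ pass through $|T_m\cap\mathbb Z^2|-1-\delta$ general points.*

As usual on toric surfaces, the nodes of these curves impose independent conditions on polynomials supported in $T_m$.

Let $\mathbb K$ be the field of complex Puiseux series in $t$, with valuation $\operatorname{val}$. The valuation of a vector is the minimum over its coordinates, and *integral* means of nonnegative valuation. We use the correspondence theorem in the following form ([Mi, Theorem 1 and Lemma 4.20], [Sh, §3]).

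**Theorem 2.4.** *Let $V'$ be the closure of the set of $\delta'$-nodal plane curves of degree $d'$. Take $\dim V'$ points of $(\mathbb K^*)^2$ with general leading coefficients, whose valuations lie in a suitable dense open set ("general position"). Then the tropicalization of any member of $V'$ through these points has the following properties.*

- *(a) It is dual to a subdivision of the Newton triangle into triangles and parallelograms.*
- *(b) Separate the branches at the crossings and remove the marked points. Then each component is a trivalent tree with exactly one unbounded end.*
- *(c) The number of members with this tropicalization is its multiplicity, the product of twice the areas of the triangles.*

It is convenient to replace $c(n,\delta)$ by its Cauchy bound.

**Notation 2.5.** Set
$$\Phi(n,\delta)=\inf_{0<q<1}(E(q)/q)^n\,q^{-\delta}\ \ge\ c(n,\delta).$$
For $0<q<1$ put $\theta=1/(1-q)$. Let $(w,\ell)$ be a random pair with law $w^2\ell q^{w\ell}/E(q)$, and set $\mu=\mathbb E[w\ell]$ and $\bar w=\mathbb E[w\mid\ell=1]$.

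**Lemma 2.6.** *(i) Uniformly in $q$,*
$$E(q)\asymp q\theta^3,\qquad \Pr(\ell=1)\asymp1,\qquad \bar w\asymp\mu\asymp\theta,\qquad \mathbb E\exp(w\ell/2\theta)=O(1).$$
*(ii) Increasing $n$ or $\delta$ by one multiplies $\Phi(n,\delta)$ by a factor between $1$ and $O((n+\delta+2)^3)$.*

*Proof.* The terms of $E$ with $\ell=1$ sum to $q(1+q)\theta^3$, and differentiating gives $\theta\le\bar w\le3\theta$. The first $x$ coefficients of $E$ have sum $O(x^3)$, so $E(q)=O(q\theta^3)$ by partial summation. The exponential moment is $E(q')/E(q)$ with $q'=q\exp(1/2\theta)$, and $1-q'\ge1/(4\theta)$. These facts imply (i).

For (ii), put $N=n+\delta+2$. The function $E(q)/q=1+O(q)$ is increasing. Hence restricting $q$ to $[1/N,1-1/N]$ changes the infimum by a bounded factor. On this interval both $E(q)/q$ and $1/q$ are $O(N^3)$. ∎

## 3. A lower bound for diagrams

There are at most $\ell$ intervals of length $\ell$ through a given gap. Choosing the sizes of the lists first, we get
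$$S(n)\le(n+1)^m\,c(n,p-n).\tag{3.1}$$
The purpose of this section is to show that this estimate loses very little.

**Proposition 3.1.** *For $m-1\le n\le p$ we have $S(n)\ge m^{-O(m)}\Phi(n,p-n)$.*

*Proof.* If $n<p$, a diagram has an edge with $w\ell>1$. If $w>1$, split it into edges of weights $w-1$ and $1$. Otherwise split its interval in two. One new edge keeps the place of the old one, and the other is inserted in a suitable list. The old diagram is determined by the new one and these two edges, so
$$S(n+1)\ge S(n)/(4p^2).\tag{3.2}$$
Starting from one edge per gap, we also see that $S(n)\ge1$. Fix a large constant $C_0$. If $n\le2C_0m$, then $\Phi(n,p-n)\le m^{O(m)}$ by Lemma 2.6, and we are done. So assume that $n>2C_0m$ and that $m$ is large.

*Step 1: a random collection of edges.* Put $k_0=\lceil C_1(p/n)\log m\rceil$ for another large constant $C_1$, and let $J$ be the set of gaps $k\ge k_0$. Call an edge *short* if $\ell=1$, and *long* if $\ell\ge2$ and $I\subset J$. We use no other edges. Given $q$, set
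$$\lambda_k=ek/\mu,\qquad \nu_k=\lambda_k\Pr(\ell=1)\asymp k/\theta .$$
For each gap $k$ and each short or long edge covering $k$, assign to $k$ an independent Poisson number of copies of the edge, with mean $\lambda_kw^2q^{w\ell}/E(q)$. Let $\Lambda$ be the sum of all these means.

Consider an outcome which satisfies (a) and (b) of Definition 2.2, with $n_k$ edges assigned to $k$. It gives $\prod n_k!/\prod X!$ diagrams, where $X$ runs over the Poisson variables. Since $n_k!\ge\lambda_k^{n_k}\exp(-\lambda_k)$, we have for every $n'$
$$S(n')\ge\exp\Big(\Lambda-\sum\lambda_k\Big)\,E(q)^{n'}q^{-p}\,\Pr\big(\text{(a) and (b) hold, with $n'$ edges}\big).\tag{3.3}$$

*Step 2: the choice of $q$.* Let $y_k$ be $ek$ minus the total weight of the long edges covering $k$. Define
$$n^*=\#\{\text{long edges}\}+\sum_k\frac{y_k}{\bar w}=\frac p{\bar w}+\sum_{\text{long}}\Big(1-\frac{w\ell}{\bar w}\Big).$$
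Since $\sum\lambda_k=p/\mu$, Lemma 2.6 gives $\operatorname{Var}n^*=O(m^2)$ and
$$p\Pr(\ell=1)/\mu\ \le\ \mathbb En^*\ =\ O(p/\theta).$$
The left side is $\asymp p/\theta$, and is $p(1-O(q))$ as $q\to0$. By continuity we can choose $q$ with $\mathbb En^*=n-C_0m$. Then $\theta\asymp p/n=O(m)$ and $1/q=O(m)$, with constants independent of $C_0$ and $C_1$.

Let $D_k$ be the distance from $k$ to $\mathbb Z\setminus J$. At most $k_0+2\ell$ gaps have $D_k<\ell$, and $\lambda_k=O(m/\theta)$. Therefore
$$\sum_k\lambda_k\Pr(\ell>D_k)=O(m\log m),\qquad \sum_k\lambda_k\,\mathbb E[w\ell;\ell>D_k]=O(\theta m\log m).\tag{3.4}$$
The first sum is an upper bound for $\sum\lambda_k-\Lambda$.

*Step 3: the long edges.* Fix $k$ and $\ell\ge2$, and consider $\sum_I\sum_{k'\in I}\lambda_{k'}$, where $I\subset J$ has length $\ell$ and contains $k$. Since $\lambda_k$ is linear in $k$, this sum equals $\ell^2\lambda_k$ if $\ell\le D_k$. It is at most $\ell^2\lambda_k$ if $\ell\le k$, and at most $2\ell^2\lambda_k$ in all cases. Using $ek=\lambda_k\mathbb E[w\ell]$, we find
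$$|\mathbb Ey_k-\bar w\nu_k|\le\lambda_k\mathbb E[w\ell;\ell>D_k]\le ek,\qquad \mathbb Ey_k\ge\bar w\nu_k-O(\theta),\qquad \operatorname{Var}y_k=O(\theta k).$$
For $0<s\le1/(4\theta)$ we likewise have
$$\log\mathbb E\exp\big(s(\mathbb Ey_k-y_k)\big)\le2s^2\lambda_k\,\mathbb E[w^2\ell\exp(sw)]=O(s^2\theta k).$$
Note that $\bar w\nu_k\asymp k$. Taking $s$ to be a small multiple of $1/\theta$, we get $\Pr(y_k\le0)\le m^{-2}$ for $k\ge k_0$, provided $C_1$ is large. For $k<k_0$ we have $y_k=ek$.

Now apply Markov's inequality with (3.4), and Chebyshev's inequality. If $C_0$ is large, then with probability at least $1/2$,
$$\text{all }y_k\ge1,\qquad \sum_k\frac{(y_k-\bar w\nu_k)^2}{\theta k}=O(m\log m),\qquad |n^*-\mathbb En^*|\le(C_0-1)m.\tag{3.5}$$

*Step 4: the short edges.* Condition on long edges satisfying (3.5), and put $x_k=1+\lfloor(y_k-1)/\bar w\rfloor$, so that $|x_k-y_k/\bar w|\le1$. We ask that gap $k$ receive exactly $x_k$ short edges, of total weight $y_k$.

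Their number is Poisson with mean $\nu_k$. It equals $x_k$ with probability at least
$$m^{-O(1)}\exp\big(-O((y_k-\bar w\nu_k)^2/\theta k)\big).$$
For $\nu_k\ge1$ this follows from Stirling's formula. For $\nu_k<1$ it holds because $x_k=O(1)$ and $1/\nu_k=O(m)$.

The weights are independent, with log-concave law proportional to $w^2q^w$. So the sum of the first $x_k-1$ weights has a log-concave law $\varpi$, whose mean lies in $(y_k-1-\bar w,\,y_k-1]$. Apply Jensen's inequality to the piecewise linear extension of $\log\varpi$. It shows that one of the integers adjacent to the mean has probability at least $\exp(-\text{entropy})$. This is at least $1/(3y_k)$, since the geometric law maximizes entropy for a given mean. The last weight must then take a prescribed value in $[1,\bar w+2]$. This has probability $m^{-O(1)}$, because $\theta$ and $1/q$ are $O(m)$.

The gaps are independent. By (3.5), with probability $m^{-O(m)}$ we obtain an outcome satisfying (a) and (b) whose number of edges lies in $[n-2C_0m,n]$. By (3.3), some $n'$ in this interval has $S(n')\ge m^{-O(m)}\Phi(n',p-n')$. We conclude by (3.2) and Lemma 2.6(ii). ∎

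## 4. From triangles to arbitrary surfaces

We now move the curves of Theorem 2.3 to $Y$. The following notation is used for both bounds.

**Notation 4.1.** Let $\Gamma=\{\sigma=0\}\in|H|$ be a smooth irreducible curve in the smooth locus of $Y$, and let $o\in\Gamma$. Choose $\xi,\tau\in H^0(H)$ with $\tau(o)\neq0$, such that $x=\xi/\tau$ and $y=\sigma/\tau$ are local coordinates at $o$. Line bundles are trivialized near $o$.

**Proposition 4.2.** *There is a constant $c_0$ such that, with $m=d-c_0$ large, we have $N^\delta_{\rm irr}(Y,L)\ge S(p-\delta)$. Moreover $p\le r=p+O(d)$.*

*Proof.* By Serre vanishing we can choose $c_0$ so that the following holds for $0\le j\le m$: the bundle $L\otimes H^{-1-j}$ has degree at least $e(m-j)+2g(\Gamma)$ on $\Gamma$, and all its sections on $\Gamma$ extend to $Y$. For $(i,j)\in T_m\cap\mathbb Z^2$, choose a section $g_{ij}$ of it with $g_{ij}|_\Gamma=x^i+O(x^{i+1})$. Put $f_{ij}=\tau\sigma^jg_{ij}\in H^0(L)$. These sections are independent, so $p\le r$, and $r=ed^2/2+O(d)=p+O(d)$.

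Let $b=em+1$. For $F=\sum a_{ij}x^iy^j$ supported in $T_m$, set
$$\iota_\varepsilon(F)=\sum a_{ij}\,\varepsilon^{-i-bj}f_{ij}.$$
Then $\iota_\varepsilon(F)(\varepsilon x,\varepsilon^by)$ tends to $F(x,y)$ locally uniformly as $\varepsilon\to0$.

Let $\Pi$ be the projective $\delta$-plane of polynomials through the general points of Theorem 2.3. It meets the toric Severi scheme transversely at each of the curves in that theorem, by Lemma 2.1. By the implicit function theorem, for small $\varepsilon$ these curves give distinct members of $\iota_\varepsilon(\Pi)$, each with $\delta$ nodes near $o$. At each such member, the locus $\mathcal B\subset|L|$ where these nodes persist is a smooth germ of codimension $\delta$, transverse to $\iota_\varepsilon(\Pi)$. Since $\tau$ divides every $f_{ij}$, the set $Z$ of these nodes imposes independent conditions on $L\otimes H^{-1}$. This remains true along $\mathcal B$.

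We claim that a general member of $\mathcal B$ is $\delta$-nodal and irreducible. Given $P\notin Z$, multiply $H^0(L\otimes H^{-1})$ by a section of $H$ vanishing at $P$ and nowhere on $Z$. We get sections of $L$ which vanish at $P$ and take arbitrary values on $Z$. As $L$ is globally generated, $P$ is not a base point of $H^0(I_Z\otimes L)$, which gives the tangent space to $\mathcal B$. By Sard's theorem, a general member of $\mathcal B$ is therefore smooth away from $Z$. It also misses the finite set $\operatorname{Sing}Y$.

The toric curve is irreducible, so all branches at its nodes are joined by paths in its normalization. These paths persist, so no node joins two different components. Since an ample curve is connected, the claim follows.

A general $\delta$-plane near $\iota_\varepsilon(\Pi)$ meets all the germs $\mathcal B$, in distinct points. This proves the proposition. ∎

## 5. An upper bound for tropical curves

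In this section we count plane tropical curves under a constraint on their dual subdivisions. Let $d'$, $M$ and $n_1$ be integers of size $O(d)$. We use the tropical coordinates
$$(a,b)=(\operatorname{val}(y/x^e),\operatorname{val}x).$$
The monomial $x^iy^j$ then has valuation $aj+b(i+ej)$. We call $i+ej$ its *level*.

**Definition 5.1.** Let $0<\varepsilon<1/4$. A *thin configuration* consists of $n$ *inner* points with $1<b<2$ and $n_1$ *outer* points with $0<b<\varepsilon$. They are rational, in general position, and lie in a strip $0<a<\varepsilon'$. We require that $10ed'\varepsilon'$ be smaller than all differences between the $b$-coordinates of the points and the numbers $0,\varepsilon,1,2$.

A tropical curve is *low* if all monomials attaining the minimum somewhere on $\{0\le a\le\varepsilon',\ b\ge1\}$ have level at most $M$.

**Proposition 5.2.** *In Theorem 2.4, suppose that the valuations form a thin configuration. For every $q\in(0,1)$, the total multiplicity of the low curves is at most*
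$$d^{O(d)}\,(E(q)/q)^n\,q^{\,n-M^2/2e-O(d)}.$$

*Proof.* Orient each tree in Theorem 2.4(b) towards its end. Two opposite edges leave each marked point. At each vertex two edges merge, and their weighted directions add. Nonvertical edges have slope at most $ed'$ in absolute value.

A rightward edge never merges with a leftward edge. Indeed, at a first such vertex, the two edges could be traced back to marked points by a rightward path and a leftward path. Both paths would lie in the strip, so by thinness they would start at the same marked point. The vertex would then lie on both sides of that point.

It follows that every vertical edge passes through a marked point. We call such an edge an *elevator*. Inside the strip, the rest of the curve consists of disjoint graphs over $[0,\varepsilon']$, each through one marked point. We call them *floors*. Each end of an elevator lies on a floor or at infinity.

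The horizontal component $h\ge1$ of the weighted direction is constant along a floor, and equals the change of level across it. Hence there are at most $ed'$ floors. An elevator of weight $w$ ending on a floor gives a vertex of multiplicity $wh$. All other vertices merge two continuations of floors. There are $O(d)$ of these, each of multiplicity at most $d'^2$.

The curve is determined by the following data:

1. the marked points which lie on floors, with the weighted directions there;
2. the two forests recording how the floors merge on either side of the strip;
3. the weight of each elevator, and where it ends.

There are $d^{O(d)}$ choices for (1) and (2). Call an elevator *ordinary* if both its ends lie on floors through inner points. Every other elevator contains an outer point, is unbounded, or crosses $b=1/2$. So there are $O(d)$ of them, and their data and multiplicities contribute a factor $d^{O(d)}$. Fix all these choices. There remain $n'$ ordinary elevators, where $n-O(d)\le n'\le n$.

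Suppose an ordinary elevator of weight $w$ joins floors with horizontal components $h$ and $h'$, and crosses floors whose components sum to $h''$. It contributes $w^2hh'$ to the multiplicity. The cells dual to its ends and crossings have total area $w\bar\ell$, where $\bar\ell=h/2+h''+h'/2$. Different elevators give different cells. For a low curve, all these cells lie in the triangle $i,j\ge0$, $i+ej\le M$. Thus
$$\sum w\bar\ell\le M^2/2e.\tag{5.1}$$

Replace each floor formally by $h$ consecutive unit floors. Then $\bar\ell$ is the average distance $\ell$ over the $hh'$ pairs of unit floors at the two ends. By convexity, $hh'q^{w\bar\ell}$ is at most the sum of $q^{w\ell}$ over these pairs. A given marked point separates at most $\ell$ pairs at distance $\ell$. Summing over the possible elevators through it therefore gives
$$\sum w^2hh'q^{w\bar\ell}\le\sum_{w,\ell}w^2\ell q^{w\ell}=E(q).$$
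By (5.1), the ordinary elevators contribute at most $q^{-M^2/2e}E(q)^{n'}$. The proposition follows since $E(q)/q\ge1$. ∎

## 6. Counting well-conditioned solutions

We next prove two lemmas. The first is a non-archimedean relative of Jensen's inequality. It bounds the number of solutions in the unit ball by the degree of a variety in a slightly larger ball, provided the Jacobian is not too small.

**Lemma 6.1.** *Let $X\subset\mathbb A^N_{\mathbb K}$ be a closed subvariety of pure dimension $J$. Let $\eta>0$ be rational, and let $X_0$ be the reduction of $t^\eta X$. Let $h_1,\dots,h_J$ be complex linear forms with finitely many common zeros on $X_0$. Let $B$ be the number of their common zeros $z\in X$ with $\operatorname{val}z>-\eta$, counted with multiplicity.*

*Let $g_1,\dots,g_N$ be polynomials of degree at most $\Delta$ with integral coefficients, such that $g_{J+1},\dots,g_N$ vanish on $X$. Let $A\ge0$ be an integer. Then the number of integral points $z\in X$ with*
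$$g_1(z)=\dots=g_N(z)=0,\qquad \operatorname{val}\det(\partial g)(z)\le A$$
*is at most $R^JB$, where $R=\lceil\Delta+(2A+2)/\eta\rceil$.*

*Proof.* Consider the system
$$g_i=s\,h_i^R\quad(i\le J),\qquad g_i=0\quad(i>J).\tag{6.1}$$
Let $z$ be one of our points, with Jacobian determinant $\gamma$. Substitute $z+\gamma\zeta$ for the unknown, put $s=\gamma^2s'$, and multiply by $\gamma^{-2}$ times the adjugate of the Jacobian matrix. The system becomes
$$\zeta+(\text{terms of order}\ge2\text{ in }\zeta)=s'\cdot(\text{polynomial in }\zeta),$$
with integral coefficients. It has a power series solution $\zeta(s')$ with integral coefficients and $\zeta(0)=0$. When $\operatorname{val}s'>0$, this gives the only solution of positive valuation.

Near $z$, the equations $g_{J+1},\dots,g_N$ define a smooth scheme of dimension $J$, which must be $X$. So the power series solution satisfies all the equations of $X$, and so do its values.

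Taking $s=t^{2A+1}$, we obtain a solution $\tilde z\in X$ of (6.1) with $\operatorname{val}(\tilde z-z)>A$. By uniqueness for $s=0$, two of our original points differ by a vector of valuation at most $A$. Hence the points $\tilde z$ are distinct.

In the coordinates $z'=t^\eta z$, all the points $\tilde z$ reduce to the origin. The first $J$ equations become
$$h_i(z')^R=t^{\eta R-2A-1}g_i(t^{-\eta}z'),$$
and they reduce to $h_i^R=0$. Intersection multiplicities are conserved under specialization [Fu, §20.3]. So the number of solutions on $t^\eta X$ reducing to the origin, with multiplicity, is the intersection multiplicity of $h_1^R,\dots,h_J^R$ with the cycle $X_0$ at the origin. This is $R^J$ times the corresponding number for $h_1,\dots,h_J$, and by the same principle that number is $B$. ∎

The second lemma shows that small Jacobians are rare. It is a resultant estimate of a kind familiar from transcendence theory [Ph].

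Use Notation 4.1. Given the inner points $(a_i,b_i)$ of a thin configuration, define $P_i\in Y(\mathbb K)$ near $o$ by
$$x(P_i)=\alpha_it^{b_i},\qquad y(P_i)=\beta_it^{eb_i+a_i},\tag{6.2}$$
with $\alpha_i,\beta_i\in\mathbb C$ general.

**Lemma 6.2.** *(i) Every nonzero section of a line bundle $\mathcal M$ on $Y$ has a monomial of level at most $\mathcal M\cdot H$ in its expansion at $o$.*

*(ii) Let $\mathcal V\subset|L|$ be as in Lemma 2.1, of degree $N$. Let $\Sigma$ be the set of its members through $P_1,\dots,P_n$, represented by sections of valuation zero. Let $G(f;P)$ be a form of degree $d^{O(1)}$ in $f\in H^0(L)$, with coefficients in $H^0(H^\nu)^{\otimes n}$, where $\nu=d^{O(1)}$. Suppose that $G(f;P)\ne0$ for all $f\in\Sigma$. Then $\operatorname{val}G(f;P)\le d^{O(1)}$ for at least $N/2$ elements of $\Sigma$.*

*Proof.* For (i), write the section as $\sigma^jf_1$ with $f_1|_\Gamma\ne0$. It contains $x^iy^j$, where $i=\operatorname{ord}_o(f_1|_\Gamma)\le\mathcal M\cdot H-ej$.

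For (ii), evaluate the Chow form of $\overline{\mathcal V}$ on the hyperplanes of the $P_i$ and a variable linear form $l$. The result is $\gamma\prod_{f\in\Sigma}l(f)$, and $\operatorname{val}\gamma\ge0$ by Gauss's lemma. If $G$ has degree $\Delta$, then
$$\mathcal R(P)=\gamma^\Delta\prod_{f\in\Sigma}G(f;P)$$
is the resultant on $\overline{\mathcal V}$ of the hyperplanes and $G$. This resultant is a polynomial of degree $\Delta N$ in each hyperplane and of degree $N$ in $G$. Thus $\mathcal R$ is a nonzero element of $H^0(\mathcal M)^{\otimes n}$, where $\mathcal M=(L^\Delta\otimes H^\nu)^N$.

On the $i$th factor, give $x$ and $y$ the weights $b_i\le3$ and $eb_i+a_i\le3e$. Choose a basis of $H^0(\mathcal M)$ whose initial forms are independent. By (i), these forms have weight at most $3\mathcal M\cdot H$. The tensor products of basis elements again have independent initial forms, so $\mathcal R$ has weighted order at most $3n\,\mathcal M\cdot H$. Since the $\alpha_i,\beta_i$ are general,
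$$\sum_{f\in\Sigma}\operatorname{val}G(f;P)\le\operatorname{val}\mathcal R(P)\le3n\,\mathcal M\cdot H=N\,d^{O(1)}.$$
All terms on the left are nonnegative, and (ii) follows. ∎

## 7. Projection to the plane

The main result of this section is the following upper bound.

**Proposition 7.1.** *Suppose the Severi scheme of $\delta$-nodal curves in $|L|$ has generically reduced components of dimension $n$, and let $N$ be their total degree. Then $n\le r-\delta+O(d)$ and*
$$N\le d^{O(d)}\,\Phi(n,\delta).$$

We first fix the data for the proof. Let $\mathcal V$ be the smooth locus of the Severi scheme in these components. Choose $\Gamma$ and $o$ so that $o$ is not a base point of any component of $\mathcal V$.

From now on, all general choices have complex coordinates which are jointly algebraically independent over a countable field of definition of these data. Thus each choice is general with respect to every object constructed from the others. Nonzero complex numbers have valuation zero, so the choices do not affect our constants.

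*The projection.* Put $k=e+4$. Let
$$\pi=[\tau^k+\epsilon_0:\tau^{k-1}\xi+\epsilon_1:\tau^{k-1}\sigma+\epsilon_2],$$
where the $\epsilon_i$ are general in $H^0(H^k\otimes\mathfrak m_o^{e+1})$. This space separates all subschemes of length at most $4$ away from $o$. The usual dimension counts give the following properties.

- The map $\pi:Y\to\mathbb P^2$ is a finite morphism. It is flat because $Y$ is Cohen–Macaulay.
- A given nodal curve $C\not\ni o$ maps birationally onto a nodal curve, and $\pi$ is generically étale along $C$.
- At the nodes of $C$, and at finitely many given points of $C$, the map $\pi$ is étale, and no other point of $C$ has the same image.
- A given curve contains no point of $\pi^{-1}(\pi(o))$ other than possibly $o$.

The affine coordinates on $\mathbb P^2$ agree with $x,y$ modulo $\mathfrak m_o^{e+1}$. This changes neither the least level occurring in a function nor the leading terms in (6.2). We therefore denote them by $x,y$ as well.

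Put $M=L\cdot H$ and $d'=kM$. The norm $\operatorname{Nm}:H^0(L)\to H^0(\mathcal O_{\mathbb P^2}(d'))$ is a polynomial map of degree $k^2e$. It sends a dense open subset of $\mathcal V$, with finite fibers, to the plane Severi variety $V'$ of curves with $\delta'=\binom{d'-1}2-p_a(L)+\delta$ nodes. We have
$$n\le\dim V'=3d'+p_a(L)-\delta-1=r-\delta+O(d).$$
This proves the first assertion of the proposition. Since $n\ge r-\delta$, it also shows that $n_1:=\dim V'-n$ is $O(d)$.

*The points.* Choose a thin configuration with
$$(e+1)\,\varepsilon\,n_1d'\deg V'<1/4,\tag{7.1}$$
and define $P_1,\dots,P_n$ by (6.2). Let $\Sigma$ be the set of the $N$ members of $\mathcal V$ through these points. Normalize them by $v(f)=1$, for a general complex linear form $v$, so that $\operatorname{val}f=0$. These curves miss $o$, and by Lemma 2.1,
$$\text{a section vanishing at the nodes of $f\in\Sigma$ and at all $P_i$ is a multiple of $f$.}\tag{7.2}$$

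Let $f_0$ be the reduction of $f\in\Sigma$. By the last property of $\pi$, the germ of $\operatorname{Nm}f_0$ at the origin is $f_0$ times a unit. By Lemma 6.2(i), it has a monomial of level at most $M$. Let $u(F)$ be a general complex linear combination of the coefficients of level at most $M$ of a polynomial $F$. Then
$$\operatorname{val}u(\operatorname{Nm}f)=0\qquad(f\in\Sigma).\tag{7.3}$$
This is the constraint which distinguishes our curves from most plane curves through the $\pi(P_i)$.

*The ambient variety.* Let $W\subset V'_{\mathbb K}$ consist of the curves through all the $\pi(P_i)$. It has pure dimension $n_1$. To recover $f$ from its norm by equations of low degree, we add $O(d)$ coordinates.

Let $s\in H^0(H^k)$ be the pullback of a general linear form. Put $L^*=H^{kd'}\otimes L^{-1}$ and $f^*=\pi^*\operatorname{Nm}(f)/f\in H^0(L^*)$. By Cayley–Hamilton, $f^*$ is polynomial in $f$. Choose complements $U\subset H^0(L)$ and $U^*\subset H^0(L^*)$ to the multiples of $s$. They have dimension $O(d)$. Let $\varphi,\varphi^*$ be the components of $f,f^*$ in $U,U^*$. Define
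$$X=\{F\in W:u(F)=1\}\times U\times U^*,\qquad \Theta(f)=\Big(\frac{\operatorname{Nm}f}{u(\operatorname{Nm}f)},\varphi,\varphi^*\Big).$$
Then $J:=\dim X=O(d)$, and by (7.3), $\Theta$ maps $\Sigma$ to integral points of $X$.

**Lemma 7.2.** *There is a rational map $\Xi$ of degree $d^{O(1)}$, with complex coefficients, which is regular on $\Theta(\Sigma)$ and satisfies $\Xi\circ\Theta=\mathrm{id}$ near $\Sigma$ in $H^0(L)_{\mathbb K}$.*

*Proof.* Choose $\omega=O(d)$ with $H^{k\omega}\otimes L^{-1}$ ample. Given $(F,\varphi,\varphi^*)$, consider the linear system
$$f_1\,(\varphi^*)^\omega=\alpha\,\pi^*F+\beta s^\omega,\qquad f_1\equiv\varphi\pmod s.\tag{7.4}$$
The unknowns are $f_1\in H^0(L)$ and global sections $\alpha,\beta$ of the appropriate bundles. The system has size $d^{O(1)}$, and its coefficients have degree at most $\omega$.

Let $\Omega$ be the open set of those $f$ for which $C=\{f=0\}$ is reduced, $u(\operatorname{Nm}f)\ne0$, the sections $f,f^*,s$ have no common zero, and $ff^*$ and $s$ have no common component. It contains $\Sigma$, by the second property of $\pi$ and the generality of $s$.

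Evaluate (7.4) at $\Theta(f)$ with $f\in\Omega$. Since $\varphi^*\equiv f^*\pmod s$, the binomial theorem gives a solution with $f_1=f$. For any solution of the homogeneous system, $f_1|_C$ is divisible by $s^\omega$, because $\varphi^*$ has no zero on $C\cap\{s=0\}$. By the choice of $\omega$ we get $f_1|_C=0$. Hence $f_1$ is a multiple of $f$, and the congruence forces $f_1=0$. Then $(\alpha,\beta)$ is a Koszul relation between $\pi^*F$ and $s^\omega$. The dimension of the space of such relations does not depend on $f$.

Thus (7.4) has constant rank on $\Theta(\Omega)$, and all its solutions have $f_1=f$. Multiply its matrix on both sides by general complex matrices to get a square matrix of that rank. Cramer's rule now gives $\Xi$. ∎

**Lemma 7.3.** *There are complex forms of degree $d^{O(1)}$ vanishing on $V'$ with the following property. At $F=\operatorname{Nm}f$, for each $f\in\Sigma$, their differentials span the same space as the evaluations at the nodes of $F$.*

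*Proof.* In general affine coordinates $(X_1,X_2)$, let $\mathfrak d_F(X_1)$ be the discriminant of $F$ with respect to $X_2$. For our $F$, and for general members of $V'$, it has $\delta'$ double roots coming from the nodes, and its other roots are simple. So the Sylvester matrix of $\mathfrak d_F$ and $\mathfrak d_F'$ has corank $\delta'$. Take its minors of size one more than its rank.

Over the completed local ring $\mathcal O$ of the space of polynomials at $F$, the cokernel of this matrix is $\bigoplus_z\mathcal O/(t_z)$. Here $t_z$ is the local equation for the persistence of the node $z$. The minors generate the corresponding Fitting ideal, which is the ideal of all the $t_z$. Finally, $dt_z$ is a nonzero multiple of evaluation at $z$. ∎

We can now prove the upper bound.

*Proof of Proposition 7.1.* **The equations.** Consider two groups of polynomials in $z=(F,\varphi,\varphi^*)$.

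- (I) The numerators of $\Theta(\Xi(z))-z$ and of $v(\Xi(z))-1$.
- (II) The polynomial $u(F)-1$, the $n$ values $F(\pi(P_i))$, and $\delta'$ general combinations of the forms in Lemma 7.3.

All have integral coefficients and degree $d^{O(1)}$. All vanish on $\Theta(\Sigma)$, and those in (II) vanish on $X$.

Let $f\in\Sigma$, and let $P$ be a node of $f$ or one of the $P_i$. By the third property of $\pi$, the value of $d\operatorname{Nm}_f(\dot f)$ at $\pi(P)$ is a nonzero multiple of $\dot f(P)$. With (7.2), this has two consequences.

First, the $n$ point conditions are independent on the image of $T_f\mathcal V$, hence on the tangent space to $V'$. The $\delta'$ nodes of a plane curve also impose independent conditions. So the polynomials (II) have independent differentials at $\Theta(f)$.

Second, a tangent vector killed by (I) is $d\Theta(\dot f)$ for some $\dot f$ with $v(\dot f)=0$. If it is also killed by (II), then $\dot f$ vanishes at the nodes and at the $P_i$, so $\dot f=0$.

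Consequently $J$ general combinations of (I), together with (II), form a square system $g$ whose Jacobian is nonzero on $\Theta(\Sigma)$. Evaluate this Jacobian at $\Theta(f)$, clear denominators, and homogenize with $v(f)$. By (7.3), this multiplies its values on $\Sigma$ by units. The result is a form $G(f;P)$ as in Lemma 6.2(ii), with $\nu=kd'$, whose coefficients do not depend on the $\alpha_i,\beta_i$. The map $\Theta$ is injective on $\Sigma$ by Lemma 7.2. So at least $N/2$ points of $\Theta(\Sigma)$ have Jacobian of valuation at most $d^{O(1)}$.

**The local degree.** Apply Lemma 6.1 with $\eta=1/4$. For the forms $h_i$, take the coordinates on $U\times U^*$ and the evaluations of $F$ at $n_1$ general complex points $Q_1,\dots,Q_{n_1}$. These have finitely many common zeros on $X_0$, because only $F=0$ vanishes at every point. Put
$$\psi(F)=\operatorname{val}u(F)-\operatorname{val}F .$$
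We obtain
$$N\le d^{O(d)}B,\qquad B=\#\{F\in W\text{ through the }Q_i:\ \psi(F)<1/4\}.\tag{7.5}$$
The multiplicities are one by Lemma 2.1.

**Moving the auxiliary points.** Multiply the coordinates of each $Q_i$ by powers of $t$, to get points $Q_i'$ lying over the outer points of the thin configuration. Let $u'$ be a general complex linear form in $F$. Evaluate the Chow form of $W$ on the hyperplanes of $n_1$ variable points and on $u-\zeta u'$. This gives a polynomial in $\zeta$ with roots $u(F)/u'(F)$. For both $Q$ and $Q'$, the valuations of these roots are the numbers $\psi(F)$.

Each coefficient is a polynomial of degree at most $n_1d'\deg V'$ in the coordinates of the points. Since the $Q_i$ are general, its valuation at $Q$ or at $Q'$ is the least valuation of one of its terms. By (7.1), passing from $Q$ to $Q'$ raises this valuation by an amount in $[0,1/4)$. The slopes of the Newton polygon therefore change by less than $1/4$. Hence
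$$B\le\#\{F\in W\text{ through the }Q'_i:\ \psi(F)<1/2\}.$$

Normalize such an $F$ by $\operatorname{val}F=0$. Then some coefficient of level at most $M$ has valuation less than $1/2$. For $0\le a\le\varepsilon'$ and $b\ge1$, the corresponding term has valuation less than $Mb+1$. Every term of level greater than $M$ has valuation at least $(M+1)b$. So the tropicalization of $F$ is low.

By Theorem 2.4 and Proposition 5.2,
$$B\le d^{O(d)}(E(q)/q)^n\,q^{\,n-M^2/2e-O(d)}$$
for all $q$. Finally, $M^2/2e=r+O(d)\le n+\delta+O(d)$. Taking the infimum over $q$ gives $B\le d^{O(d)}\Phi(n,\delta+O(d))$. We conclude by (7.5) and Lemma 2.6(ii). ∎

## 8. Proof of the main theorem, and examples

*Proof of Theorem 1.4.* Suppose $0\le\delta\le r-Cd$, with $C$ large enough that $p-\delta\ge m-1$. Propositions 4.2 and 3.1 and Lemma 2.6(ii) give
$$N^\delta_{\rm irr}(Y,L)\ge S(p-\delta)\ge d^{-O(d)}\Phi(r-\delta,\delta).$$
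Summing Proposition 7.1 over the $O(d)$ possible dimensions gives
$$N^\delta_{\rm tot}(Y,L)\le d^{O(d)}\Phi(r-\delta,\delta).$$
To replace $\Phi$ by $c$, note that $c(n,\delta)$ is nondecreasing in $n$. By (3.1),
$$\Phi(r-\delta,\delta)\ge c(r-\delta,\delta)\ge c(p-\delta,\delta)\ge d^{-O(d)}S(p-\delta)\ge d^{-O(d)}\Phi(r-\delta,\delta).$$

If $\delta>r-Cd$, every generically reduced component has dimension $n=O(d)$. Since $\Phi(0,\delta)=1$, we have $\Phi(n,\delta)\le d^{O(d)}$, and Proposition 7.1 gives the last assertion. ∎

*Proof of Corollary 1.5.* Apply the estimates above with $H$ a very ample power of $L$, and with $L_0$ running over the smaller powers. We have $\log\Phi(r-\delta,\delta)=r\,\kappa(\delta/r)$. The function $\kappa$ is concave, upper semicontinuous and nonnegative, with $\kappa(0)=0$. It is therefore continuous on $[0,1)$, and the corollary follows. ∎

We conclude with the two ends of the range, and a comparison between surfaces.

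**Example 8.1.** From $\log(E(q)/q)=6q-6q^2+\cdots$ we obtain, as $\rho\to0$,
$$\kappa(\rho)=\rho\log(6/\rho)+\rho-\tfrac76\rho^2+O(\rho^3).$$
This is the Legendre transform of $2(3t-21t^2+\cdots)$. It agrees with the coefficients $A(1)=3$ and $A(2)=-21$ of $L^2$ computed in [LO].

**Example 8.2.** As $s\to0$ we have $E(\exp(-s))\sim\pi^2/(3s^3)$. Suppose the number of point conditions $n=r-\delta$ satisfies $n/(d\log d)\to\infty$ and $n/d^2\to0$. Then on every surface
$$N^\delta(Y,L)^{1/n}\sim\frac{\pi^2\exp(3)}{81}\Big(\frac rn\Big)^3.$$

**Example 8.3.** Let $Y\subset\mathbb P^3$ be any normal quintic surface. For $\delta\le\frac52d^2-Cd$, the number $N^\delta(Y,\mathcal O(d))$ agrees, up to a factor $d^{O(d)}$, with the Severi degree of $\delta$-nodal plane curves of degree $\lfloor\sqrt5\,d\rfloor$.
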